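\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\def\C{\mathbb C}
\def\R{\mathbb R}
\def\Z{\mathbb Z}
\def\P{\mathbb P}
\def\O{\mathcal O}
\def\L{\mathcal L}
\def\p{\partial}
\def\bp{\bar\partial}
\def\Spin{{\rm Spin}}
\def\SU{{\rm SU}}
\def\SO{{\rm SO}}
\def\Re{{\rm Re}\,}
\def\hook{\,\lrcorner\,}

\begin{document}

\title{Compact Spin(7) manifolds with isolated conical singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct a compact $8$-dimensional space with exactly one singular point whose smooth part is simply connected and carries a Ricci-flat metric with holonomy group $\Spin(7)$. At the singular point the metric converges at a polynomial rate to the Stenzel cone over $\SO(5)/\SO(3)$. To our knowledge this is the first compact example of exceptional holonomy with an isolated conical singularity that is not an orbifold point. The main step extends the Hein-Sun description of harmonic functions of at most quadratic growth on a Calabi-Yau cone to infinitesimal $\Spin(7)$ deformations. On the quadric cone this leaves one complex obstruction, which we remove by a symmetry of order $9$.
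\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Motivation and background}

\begin{defi}\label{d:conifold}
A \emph{$\Spin(7)$-structure} on an $8$-manifold is a $4$-form $\Phi$ that is pointwise equivalent to the form $\Phi_0=\frac12\omega_0^2+\Re\Omega_0$ on $\C^4$. It determines a metric and an orientation, and is \emph{torsion-free} if $d\Phi=0$. A \emph{$\Spin(7)$ cone} is a torsion-free structure $\Phi_C$ on $C=\R^+\times Y$ with metric $dr^2+r^2g_Y$, where $Y$ is closed and connected.

A \emph{compact $\Spin(7)$ conifold} is a connected torsion-free $(M,\Phi)$ that is the union of a compact set and finitely many ends of the following kind. Each end is the image of $\{r<r_0\}$ in some $\Spin(7)$ cone under a chart $P$ with
\begin{equation}\label{e:conical}
|\nabla^j(P^*\Phi-\Phi_C)|=O(r^{\lambda-j})\quad\text{as }r\to0
\end{equation}
for some $\lambda>0$ and all $j\geq0$. The metric completion of $M$ is compact. It adds one \emph{singular point} for each end.
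\end{defi}

A torsion-free $\Spin(7)$-structure is parallel, and its metric is Ricci-flat with holonomy contained in $\Spin(7)$. Joyce \cite{J96,J99,Jbook} constructed compact manifolds and orbifolds whose holonomy is all of $\Spin(7)$, and did the same for $G_2$. After orbifold points, isolated cones are the simplest singularities that such metrics can have. It has been an open problem whether a compact space of exceptional holonomy can have one that is not flat.

A good deal is known around this problem. For compact $G_2$ conifolds, Karigiannis \cite{Kar} developed the desingularization theory and Karigiannis-Lotay \cite{KL} the deformation theory, in the absence of examples. Lehmann \cite{Leh1} studied deformations of asymptotically conical $\Spin(7)$ manifolds. \emph{Noncompact} metrics with a conical singularity and holonomy $G_2$ or $\Spin(7)$ were found by Foscolo-Haskins-Nordstr\"om \cite{FHN} and Lehmann \cite{Leh2}. They have cohomogeneity one, which Bochner's theorem rules out in the compact case. G.~Chen \cite{Chen} tried to build compact $G_2$ spaces with nodes along circles and met an infinite-dimensional obstruction space.

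The first compact Ricci-flat spaces with non-flat isolated cones are the Calabi-Yau varieties of Hein-Sun \cite{HS}, whose theorem was extended by Chiu-Sz\'ekelyhidi \cite{CS} and Zhang \cite{Zh}. In complex dimension $4$ these are $\Spin(7)$ conifolds. However, they and their finite quotients are locally K\"ahler, and their restricted holonomy lies in $\SU(4)$. We know of no earlier compact example that is not locally K\"ahler.

\subsection{Main theorem}

Our input is the data of Joyce's construction \cite{J99}, with nodes and a symmetry group added. A \emph{node} is a singularity isomorphic to the vertex of $\{\sum z_i^2=0\}\subset\C^5$. A \emph{$\Z_4$-point} is one isomorphic to the vertex of $\C^4/\langle i\rangle$.

\begin{defi}\label{d:adm}
A triple $(X,\sigma,G)$ is \emph{admissible} if the following hold.

(1) $X$ is a projective $4$-fold with trivial canonical bundle and an ample line bundle $L$, and $X^{reg}$ is simply connected. Every singularity is a node or a $\Z_4$-point, and both kinds occur.

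(2) $\sigma$ is an antiholomorphic involution with $\sigma^*c_1(L)=-c_1(L)$. Its fixed points are exactly the $\Z_4$-points.

(3) $G$ is a group of odd order of automorphisms of $X$ that commute with $\sigma$ and preserve $c_1(L)$ and the holomorphic volume form. At each node $x$, the stabilizer $G_x$ acts on the Zariski tangent space and multiplies the quadratic form defining the tangent cone by a \emph{nontrivial} character.
\end{defi}

Let $Q=\{\sum z_i^2=0\}\setminus\{0\}\subset\C^5$, with the Stenzel cone metric \cite{Ste}. Its radius function is a constant multiple of $|z|^{3/4}$, and its link is the Stiefel manifold $\SO(5)/\SO(3)$. Let $N$ be Joyce's ALE manifold $K_{\P^3}/\Z_2$, recalled in Section \ref{s:quotient}.

\begin{thm}\label{t:main}
Let $(X,\sigma,G)$ be admissible. Let $M$ be obtained from $X^{reg}/\sigma$ by gluing in a copy of $N$ at each $\Z_4$-point. Then $M$ is simply connected, and it carries the structure of a compact $\Spin(7)$ conifold with holonomy group $\Spin(7)$. It has one singular point for each pair $\{x,\sigma x\}$ of nodes, and the cone at each of them is $Q$.
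\end{thm}

In Section \ref{s:example} we find an admissible hypersurface of degree $12$ in $\P(1,1,1,1,4,4)$ with two nodes and $G=\Z_9$. This gives the following.

\begin{cor}\label{c:main}
There is a compact $\Spin(7)$ conifold with holonomy group $\Spin(7)$ and exactly one singular point, at which the metric is polynomially asymptotic to the Stenzel cone.
\end{cor}

Ricci-flat metrics are real analytic, so the local holonomy of these metrics is $\Spin(7)$ at every point. In particular they are nowhere K\"ahler. The tangent cone itself has holonomy $\SU(4)$. We do not produce a cone of holonomy $\Spin(7)$, nor any $G_2$ example; see Section \ref{s:discussion}.

\subsection{Outline of proof}

By \cite{HS,Zh}, the quotient $X/\sigma$ is a $\Spin(7)$ conifold. Following Joyce, we resolve its orbifold points with respect to a second complex structure. This gives a $\Spin(7)$-structure with small torsion, and the task is to remove the torsion.

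The linearized equation is $d\eta=d\psi$ for an anti-self-dual $4$-form $\eta$. It always has a solution in $L^2$. Near a conical point, however, this solution may contain closed homogeneous terms of size $r^\lambda$ with $-4<\lambda\leq0$. Such terms would destroy the singularity or change its cone. The role of such terms in the deformation theory of conifolds is familiar from \cite{KL,Leh1}.

The openness argument of \cite{HS} faces the same difficulty for the Monge-Amp\`ere equation, where the bad terms come from harmonic functions of at most quadratic growth. The key idea there is that on a Calabi-Yau cone these are all explained by complex geometry and are therefore harmless. In Section \ref{s:obstructions} we carry this idea over to $4$-forms. Contraction with $r\p_r$ and solution of a $\bp$-equation reduce the problem to harmonic $1$-forms, where the results of \cite{HS} apply. What remains is a class in $H^1(C,T_C)$ and an eigenform on the link. On $Q$ the eigenform vanishes by a Casimir estimate, and the class vanishes by condition (3). Every bad term is then a Lie derivative of $\Phi_C$.

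In Section \ref{s:gluing} we subtract these Lie derivatives and solve the nonlinear equation. The $L^2$ norm of a $4$-form is conformally invariant in dimension $8$. This lets us replace a tiny neighborhood of each singular point by the exact cone, with uniform estimates, so that all linear analysis at the singularities takes place on exact cones. In Section \ref{s:holonomy} we check the hypotheses for $X/\sigma$, compute the holonomy, and give the example.

\section{Obstructions}\label{s:obstructions}

Section \ref{s:harm} fixes notation and recalls what we need about harmonic tensors on cones. Section \ref{s:asd} gives a criterion for the obstructions on a Calabi-Yau cone to vanish, and Section \ref{s:quadric} verifies it for $Q$.

\subsection{Harmonic tensors on cones}\label{s:harm}

A $\Spin(7)$-structure splits the $4$-forms as $\Lambda_1\oplus\Lambda_7\oplus\Lambda_{27}\oplus\Lambda_{35}$, where $\Lambda_{35}$ is the bundle of anti-self-dual (ASD) forms. The tangent space at $\Phi$ to the set of $\Spin(7)$-structures is
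$$\Lambda_{\rm tan}=\Lambda_1\oplus\Lambda_7\oplus\Lambda_{35};$$
see \cite[Section 10.5]{Jbook}. If $\Phi$ is torsion-free, then $\L_V\Phi=d(V\hook\Phi)$ is a closed section of $\Lambda_{\rm tan}$ for every vector field $V$.

On a cone we write $E=r\p_r$. Then $\nabla E={\rm Id}$, so the contraction of $E$ with the curvature tensor vanishes. A tensor $\theta$ has \emph{rate} $\lambda$ if $\nabla_E\theta=\lambda\theta$. For a $k$-form this means $\L_E\theta=(\lambda+k)\theta$.

\begin{defi}\label{d:rigid}
Let a finite group $\Gamma$ act on a $\Spin(7)$ cone $C$, preserving $r$ and $\Phi_C$. We call $C$ \emph{$\Gamma$-rigid} if every $\Gamma$-invariant closed ASD $4$-form of rate $\lambda\in(-4,0]$ equals $\L_V\Phi_C$ for a vector field $V$ of rate $\lambda+1$.
\end{defi}

By averaging, $V$ can then be taken to be $\Gamma$-invariant.

\begin{lem}\label{l:rough}
Let $\theta,\theta_1$ be tensors of rate $\nu$ on an $8$-dimensional cone.

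{\rm(1)} If $\nabla^*\nabla\theta=0$ and $-6<\nu<0$, then $\theta=0$.

{\rm(2)} If $\nabla^*\nabla(\theta+(\log r)\theta_1)=0$ and $\nu\neq-3$, then $\theta_1=0$.
\end{lem}

\begin{proof}
Trivialize by radial parallel transport. Then $\nabla^*\nabla=-\p_r^2-7r^{-1}\p_r+r^{-2}A$, where $A$ is a nonnegative self-adjoint operator on $Y$. In (1), $A\theta=\nu(\nu+6)\theta$ with $\nu(\nu+6)<0$. In (2),
$$(A-\nu(\nu+6))\theta_1=0,\qquad (A-\nu(\nu+6))\theta=(2\nu+6)\theta_1.$$
Now pair the second equation with $\theta_1$ over $Y$.
\end{proof}

For the rest of this section $C$ is a Calabi-Yau cone of complex dimension $4$. We write $J$ for the complex structure, $\omega=g(J\cdot,\cdot)$, $\xi=JE$, and $\Phi_C=\frac12\omega^2+\Re\Omega$. Note that $\nabla\xi=J$. On $1$-forms and $(3,0)$-forms the Hodge Laplacian equals $\nabla^*\nabla$.

\begin{lem}[Cheeger-Tian, Hein-Sun]\label{l:HS}
{\rm(1)} A real harmonic $1$-form of rate $\nu\in(-6,1]$ vanishes if $\nu<0$. Otherwise it equals $dh+c\,r\,dr+K^\flat$. Here $h$ is a harmonic function of rate $\nu+1$, $c\in\R$, and $K$ is a Killing field with $Kr=0$ and $[E,K]=0$. Both $c$ and $K$ vanish unless $\nu=1$.

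{\rm(2)} A real harmonic function whose rate lies in $[1,2]$ is a sum $h_1+h_2$ of harmonic functions of that rate, where $h_1$ is pluriharmonic and $\nabla h_2$ is a holomorphic vector field.
\end{lem}

Part (1) is Lemma \ref{l:rough}(1) together with \cite[Lemma 7.27]{CT}, in the form \cite[Lemma 2.17]{HS}. Part (2) is \cite[Theorem 2.14(1)(2)]{HS}.

\subsection{Closed anti-self-dual forms on Calabi-Yau cones}\label{s:asd}

Call a $2$-form $u$ on $Y$ \emph{transverse primitive} if $\xi\hook u=0$ and $u$ is a primitive $(1,1)$-form on the contact distribution $\xi^\perp$. Recall that $C$ does not include the vertex.

\begin{thm}\label{t:cone}
Suppose that $C$ has holonomy $\SU(4)$. Let a finite group $\Gamma$ act on $C$ preserving $r,\omega,\Omega$. Assume that

{\rm(a)} the holomorphic tangent bundle satisfies $H^1(C,T_C)^\Gamma=0$;

{\rm(b)} $\|du\|_{L^2}^2>8\|u\|^2_{L^2}$ for all nonzero coclosed transverse primitive $u$ on $Y$.

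\noindent Then every $\Gamma$-invariant closed ASD $4$-form $\eta$ of rate $\lambda\in(-4,0]$ equals $\L_{\nabla h}\Phi_C$ for a harmonic function $h$ of rate $\lambda+2$. In particular, $C$ is $\Gamma$-rigid.
\end{thm}

\begin{proof}
An ASD form decomposes uniquely as
$$\eta=\omega\wedge\gamma+\Re\mu,$$
where $\gamma$ is a real primitive $(1,1)$-form and $\mu$ is a primitive $(3,1)$-form. Both have rate $\lambda$. Since $\eta$ is closed and ASD, it is harmonic, and hence so are $\gamma$ and $\mu$.

We will use two standard facts. First, the parallel $2$-forms on $C$ are the multiples of $\omega$. Therefore every Killing field preserves $\omega$ and is holomorphic. Second, for a real function $h$, the $(4,0)$-part of $\L_{\nabla h}\Omega$ is $\frac12(\Delta h)\Omega$.\medskip

\noindent\emph{Step 1: We may assume that $E\hook\gamma=0$.} The $1$-form $d^*\gamma$ is harmonic of rate $\lambda-1\in(-5,-1]$, so it vanishes. By the Weitzenb\"ock formula and Ricci-flatness, $(\nabla^*\nabla\gamma)_{ij}$ is a multiple of $R_{ikjl}\gamma^{kl}$, which $E$ annihilates. Therefore
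$$\nabla^*\nabla(E^i\gamma_{ij})=E^i(\nabla^*\nabla\gamma)_{ij}-2\nabla^i\gamma_{ij}=0.$$
So $E\hook\gamma$ is harmonic of rate $\lambda+1\in(-3,1]$. By Lemma \ref{l:HS}(1), it vanishes or equals $dh+c\,r\,dr+K^\flat$. In the second case, contracting with $E$ gives $(\lambda+2)h+cr^2=0$. As $h$ is harmonic and $r^2$ is not, $c=0$ and $h=0$. Thus there is nothing to prove unless $\lambda=0$ and $E\hook\gamma=K^\flat$.

In that case $K$ preserves $\omega$ and commutes with $E$. Hence $K=J\nabla f$ for the $\Gamma$-invariant function $f=-\frac12\omega(K,E)$ of rate $2$. The field $\nabla f=-JK$ is holomorphic, so $dK^\flat=\L_{\nabla f}\omega$ has type $(1,1)$. This form is closed and coclosed, and $E\hook dK^\flat=\L_EK^\flat=2K^\flat$.

Put $\gamma'=\gamma-\frac12dK^\flat$. Then $d^*\gamma'=0$ and $E\hook\gamma'=0$, and $\xi\hook\gamma'=0$ by $J$-invariance. Taking the divergence of the last equation and using $\nabla\xi=J$ gives $\langle\gamma',\omega\rangle=0$. Hence $dK^\flat$ is primitive, which means that $\Delta f=0$. It follows that $\L_{\nabla f}\Omega=0$ and $\L_{\nabla f}\Phi_C=\omega\wedge dK^\flat$. Subtracting $\frac12\L_{\nabla f}\Phi_C$ from $\eta$ replaces $\gamma$ by $\gamma'$.\medskip

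\noindent\emph{Step 2: Then $\gamma=0$.} We now have $\gamma=r^au$, where $a=\lambda+2\in(-2,2]$ and $u$ is a transverse primitive form on $Y$. The equations $d^*\gamma=0$ and $d^*d\gamma=0$ on the $8$-dimensional cone give
$$d_Y^*u=0,\qquad d_Y^*d_Yu=a(a+2)u.$$
Since $a(a+2)\leq8$, assumption (b) shows that $u=0$.\medskip

\noindent\emph{Step 3: The $(3,1)$-part.} Now $\eta=\Re\mu$. Comparing types in $d\eta=0$ gives $\p\mu=\bp\mu=0$, and $*\mu=-\mu$ then gives $\bp^*\mu=0$. Contraction with $\Omega$ identifies $T_C$ with the bundle of holomorphic $3$-forms, $\Gamma$-equivariantly. So by (a), $\mu=\bp\beta$ for a smooth $(3,0)$-form $\beta$ on $C$.

We claim that $\beta$ can be chosen of rate $\lambda+1$. The flow of $\xi$ generates a compact torus of holomorphic isometries. The harmonic forms of rate $\lambda$ form a finite-dimensional representation of this torus, so $\mu$ is a finite sum of weight vectors. It suffices to treat each of them. Averaging $\beta$ against the corresponding character, we may assume that $\L_\xi\beta=ik\beta$ for some $k\in\R$.

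Let $b=\lambda+4$. The $(3,0)$-form $\beta_1=\L_E\beta-b\beta$ is holomorphic and satisfies $\L_\xi\beta_1=ik\beta_1$. Hence $\L_E\beta_1=k\beta_1$. If $k\neq b$, we replace $\beta$ by $\beta-(k-b)^{-1}\beta_1$, which has rate $\lambda+1$. If $k=b$, then both $\beta_1$ and $\beta-(\log r)\beta_1$ have rate $\lambda+1\neq-3$. Also $\beta$ is harmonic, because $\bp^*\bp\beta=\bp^*\mu=0$. So $\beta_1=0$ by Lemma \ref{l:rough}(2). This proves the claim.

Write $\beta=V\hook\Omega$ for a real vector field $V$. Since $\beta$ is harmonic and $\Omega$ is parallel, $V^\flat$ is a harmonic $1$-form of rate $\lambda+1$. Moreover $\mu$ is the $(3,1)$-part of $\L_V\Omega=d\beta$. By Lemma \ref{l:HS}, either $V=0$ or
$$V=\nabla h_1+(\nabla h_2+cE+K)$$
with $h_1$ pluriharmonic. The field in brackets is holomorphic, so it does not contribute to $\mu$. Since $h_1$ is pluriharmonic, $\L_{\nabla h_1}\omega=0$ and $\L_{\nabla h_1}\Omega$ has no $(4,0)$-part. Therefore $\L_{\nabla h_1}\Phi_C=\Re\mu=\eta$.
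\end{proof}

\subsection{The quadric cone}\label{s:quadric}

Write $q=\sum z_i^2$. The flow of $\xi$ on $Q$ is $z\mapsto e^{4is/3}z$.

\begin{prop}\label{p:quadric}
The cone $Q$ has holonomy $\SU(4)$. Let $\Gamma\subset{\rm GL}(5,\C)$ be a finite group that preserves $Q,\omega,\Omega$ and multiplies $q$ by a nontrivial character $\chi$. Then $Q$ is $\Gamma$-rigid.
\end{prop}

\begin{proof}
The link is simply connected and is not a sphere, so $Q$ is irreducible by Gallot's theorem \cite{Gal}. By Berger's classification the holonomy is $\SU(4)$ or ${\rm Sp}(2)$. A parallel $(2,0)$-form $\varpi$ satisfies $\L_\xi\varpi=2i\varpi$. The flow of $\xi$ has period $3\pi/2$ and $e^{3\pi i}\neq1$, so $\varpi=0$. This excludes ${\rm Sp}(2)$. It remains to check the two assumptions of Theorem \ref{t:cone}.\medskip

(a) This is Schlessinger's computation \cite{Sch}. On $Q$ we have the exact sequence $0\to T_Q\to\O^5\to\O\to0$, whose last map is $dq$. The affine quadric $\bar Q$ is Stein and has depth $4$ at the vertex. So $H^0(Q,\O)=\O(\bar Q)$ and $H^1(Q,\O)=0$ by \cite{Sj}. Hence
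$$H^1(Q,T_Q)=\O(\bar Q)/(z_1,\ldots,z_5)\cong\C.$$
The generator is the section of the normal bundle dual to $dq$, on which $\Gamma$ acts by $\chi^{-1}$. So there are no invariants.\medskip

(b) The link $Y$ is a circle bundle over the Hermitian symmetric space $D=\SO(5)/H$, where $H=\SO(2)\times\SO(3)$. The quotient metric $g_D$ has ${\rm Ric}=8g_D$, so it is induced by $-\frac1{16}$ times the Killing form. For this inner product, the Casimir operator of $\SO(5)$ acts on the representation of highest weight $(\ell_1,\ell_2)$, $\ell_1\geq\ell_2\geq0$, by
$${\rm Cas}_{\SO(5)}=\tfrac83\big(\ell_1(\ell_1+3)+\ell_2(\ell_2+1)\big).$$
The Casimir operator of $H$ acts on the character of weight $m$ of $\SO(2)$ by $\frac83m^2$.

Let $u$ be a coclosed transverse primitive form. After complexifying and decomposing, we may assume that $\L_\xi u=\frac43imu$ with $m\in\Z$, and that $u$ lies in the isotypic component of type $(\ell_1,\ell_2)$. Then $u$ is a section of $\Lambda^{1,1}_0D\otimes\O(m)$. It satisfies $(d^\nabla)^*u=0$ and
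$$\|du\|^2=\|d^\nabla u\|^2+\tfrac{16}{9}m^2\|u\|^2 .$$

We compute $\|d^\nabla u\|^2$ from the Weitzenb\"ock formula. On a homogeneous bundle over a symmetric space, $\nabla^*\nabla={\rm Cas}_{\SO(5)}-{\rm Cas}_H$. The Riemannian curvature term on forms is the Casimir operator of $H$ on the bundle of forms; see \cite{SW}. The curvature of $\O(m)$ contributes a multiple of the derivation $J$, which vanishes on $(1,1)$-forms. Finally, $\SO(2)$ acts trivially on $\Lambda^{1,1}$, so ${\rm Cas}_H$ on the tensor product is the sum of its values on the two factors. Altogether,
\begin{equation}\label{e:casimir}
\frac{\|du\|^2}{\|u\|^2}=\frac83\big(\ell_1(\ell_1+3)+\ell_2(\ell_2+1)\big)-\frac83m^2+\frac{16}9m^2.
\end{equation}

By Frobenius reciprocity, $\pm m$ is an $\SO(2)$-weight of the representation, so $|m|\leq\ell_1$. The fiber $\Lambda^{1,1}_0$ is the space of trace-free $3\times3$ matrices, which has no $\SO(3)$-invariant vector. So the representation is nontrivial and $\ell_1\geq1$. Hence \eqref{e:casimir} is at least
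$$\tfrac{16}9\ell_1^2+8\ell_1\geq\tfrac{88}9>8.\qedhere$$
\end{proof}

\begin{rmk}
The spectrum of $\SO(5)/\SO(3)$ has been studied by such methods in the physics literature \cite{CDDF}. The generator of $H^1(Q,T_Q)$ is the smoothing $\{q=\epsilon\}$. It has rate $-8/3$ \cite{CH}, which lies in $(-4,0]$. This is why a symmetry is needed.
\end{rmk}

\section{Gluing}\label{s:gluing}

In this section $(M_0,\Phi)$ is any compact $\Spin(7)$ conifold with an action of a finite group $G$ preserving $\Phi$. We assume that its singular points are divided into two $G$-invariant sets $S_{\rm orb}$ and $S_{\rm con}$ with the following properties.

(A) A neighborhood of each $p\in S_{\rm orb}$ is the quotient of a smooth torsion-free $\Spin(7)$ ball by a finite group $\Gamma_p$. We are given a complete torsion-free $(N_p,\Phi_p)$ which outside a compact set is identified with the end of the tangent cone $\R^8/\Gamma_p$. There,
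$$\Phi_p=\Phi_0+d\beta_p,\qquad|\nabla^j\beta_p|=O(|y|^{-7-j})\quad(y\in\R^8).$$
The action of $G$ on these tangent cones extends to $\bigsqcup N_p$ and preserves the forms $\Phi_p$ and $\beta_p$.

(B) At each $x\in S_{\rm con}$, the chart in \eqref{e:conical} is equivariant for an action of $G_x$ on the cone $C_x$ as in Definition \ref{d:rigid}, and $C_x$ is $G_x$-rigid.

Let $M$ be obtained by gluing $N_p$ into $M_0$ at each $p\in S_{\rm orb}$.

\begin{thm}\label{t:glue}
For all small $t>0$ there is a torsion-free structure $\Phi^t$ that makes $M$ a compact $\Spin(7)$ conifold with cones $C_x$, $x\in S_{\rm con}$. As $t\to0$, $\Phi^t\to\Phi$ in $C^1$ on compact subsets of $M_0$.
\end{thm}

If $S_{\rm con}$ is empty, this is due to Joyce \cite[Chapters 13 and 15]{Jbook}. The combination of a global $L^2$ bound with local elliptic estimates used below is his. Section \ref{s:lincone} provides the additional estimate at the conical points.

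Fix $\alpha\in(0,1)$. An ASD form satisfies $d^*\eta=*d\eta$. So elliptic regularity for $d+d^*$ applies to the equation $d\eta=d\psi$. On a ball $B$ of bounded geometry it gives
\begin{equation}\label{e:schauder}
\|\eta\|_{C^{1,\alpha}(\frac12B)}\leq c\big(\|\psi\|_{C^{1,\alpha}(B)}+\|\eta\|_{L^2(B)}\big)
\end{equation}
for all ASD weak solutions $\eta\in L^2$.

\subsection{The linear problem on a cone}\label{s:lincone}

On a cone, $C^{1,\alpha}_\nu$ denotes the usual weighted H\"older space of forms of size $O(r^\nu)$.

\begin{lem}\label{l:lincone}
Let $C$ be $\Gamma$-rigid and let $\delta>0$ be sufficiently small. There are a constant $c$ and a finite-dimensional normed space $\mathcal V$ of $\Gamma$-invariant vector fields with the following properties. Each $V\in\mathcal V$ is a sum of fields with rates in $(-3,1]$, and $\L_V\Phi_C$ is ASD.

Suppose that $\psi\in C^{1,\alpha}_{2\delta}$ and $\eta\in L^2$ are $\Gamma$-invariant $4$-forms on $\{r<3\}$, that $\eta$ is ASD, and that $d\eta=d\psi$. Then there is $V\in\mathcal V$, depending linearly on $(\psi,\eta)$, with
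$$|V|+\|\eta-\L_V\Phi_C\|_{C^{1,\alpha}_\delta(r<2)}\leq cA,\qquad A:=\|\psi\|_{C^{1,\alpha}_{2\delta}(r<3)}+\|\eta\|_{L^2(r<3)}.$$
\end{lem}

\begin{proof}
Put $s=\log r$ and use the conformal metric $ds^2+g_Y$. This changes neither anti-self-duality nor the $L^2$ norm of $4$-forms. A $4$-form of size $r^\nu$ on the cone has size $e^{(4+\nu)s}$ on the cylinder. In this proof $*$ is the Hodge star of $Y$.

The operator $-d_Y*$ is symmetric on the $4$-forms of $Y$. On closed $4$-forms its square is the Hodge Laplacian. So the closed $4$-forms have an orthonormal basis of eigenforms $e_j$, with real eigenvalues $m_j$ and $|m_j|\to\infty$. The forms
$$\eta_j=e^{m_js}(e_j-ds\wedge *e_j)$$
are closed and ASD, of rate $m_j-4$. Take $\delta$ so small that no $m_j$ lies in $(4,4+2\delta]$, and put $\kappa=4+\delta$.

Write $\eta=b-ds\wedge*b$ and $\psi=\psi'+ds\wedge\psi''$, and put $e=b-\psi'$. The equation $d\eta=d\psi$ says that
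$$d_Ye=0,\qquad\p_se=-d_Y*(e+\psi'+*\psi'').$$
Let $x_j(s)=\langle e,e_j\rangle_{L^2(Y)}$ and $y_j(s)=\langle\psi'+*\psi'',e_j\rangle_{L^2(Y)}$. Then
$$x_j'=m_j(x_j+y_j),\qquad\sum_jy_j(s)^2\leq cA^2e^{2(4+2\delta)s}.$$
Choose $s_1\in(\log\frac52,\log3)$ with $\sum x_j(s_1)^2\leq cA^2$. For $s\leq s_1$ we have
\begin{align*}
x_j(s)&=c_je^{m_js}+m_j\int_{-\infty}^se^{m_j(s-s')}y_j(s')\,ds'&&\text{if }m_j\leq4,\\
x_j(s)&=x_j(s_1)e^{m_j(s-s_1)}-m_j\int_s^{s_1}e^{m_j(s-s')}y_j(s')\,ds'&&\text{if }m_j>4+2\delta.
\end{align*}
The constants $c_j$ depend linearly on $(\psi,\eta)$. If $m_j\leq0$, then $c_j=0$ because $x_j\in L^2$. For the finitely many $j$ with $0<m_j\leq4$, evaluation at $s_1$ gives $|c_j|\leq cA$.

Use the norm $\|e^{-\kappa s}\,\cdot\,\|_{L^2(-\infty,s_1)}$. By Young's inequality, the norm of each integral term is at most $|m_j|/|m_j-\kappa|$ times the norm of $y_j$. This factor is bounded independently of $j$. In the second line, the first term has norm at most $c|x_j(s_1)|$. Summing squares over $j$, we obtain
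$$\Big\|e^{-\kappa s}\Big(\eta-\sum_{0<m_j\leq4}c_j\eta_j\Big)\Big\|_{L^2(s<s_1)}\leq cA .$$
By \eqref{e:schauder} on the cylinder, $\eta-\sum c_j\eta_j$ is bounded by $cA$ in $C^{1,\alpha}_\delta(r<2)$.

The part of $\sum c_j\eta_j$ of any given rate is $\Gamma$-invariant, because $\Gamma$ commutes with the spectral projections. By rigidity it is a Lie derivative of $\Phi_C$. To define $\mathcal V$, choose one invariant homogeneous vector field for each element of a homogeneous basis of the invariant forms in the span of these $\eta_j$.
\end{proof}

\subsection{The approximate solution}\label{s:approx}

All choices below are $G$-invariant, and all constants are independent of $t$.

Near $p\in S_{\rm orb}$ use geodesic normal coordinates $y$. There $\Phi-\Phi_0=O(|y|^2)$. Radial integration gives $\Phi=\Phi_0+d\beta$ with $\beta=O(|y|^3)$. After rescaling $N_p$ by $t$, its $4$-form is $\Phi_0+d\beta_{p,t}$ with $\beta_{p,t}=O(t^8|y|^{-7})$. We interpolate between $\beta_{p,t}$ and $\beta$ by a cut-off function on $\{t^{4/5}\leq|y|\leq2t^{4/5}\}$.

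Near $x\in S_{\rm con}$, radial integration gives $\Phi=\Phi_{C_x}+d\beta$ with $\beta=O(r^{1+\lambda})$. We cut off $\beta$ on $\{3t\leq r\leq4t\}$, so that it vanishes for $r\leq3t$.

This produces a closed $4$-form $\tilde\Phi_t$ on $M$, which is a $\Spin(7)$-structure outside the gluing annuli. On these annuli, let $\Phi_t$ be the pointwise nearest $\Spin(7)$-structure with respect to the cone metric. Elsewhere let $\Phi_t=\tilde\Phi_t$. Then $\phi=\tilde\Phi_t-\Phi_t$ is smooth and supported in the annuli. With all scale-invariant derivatives,
\begin{equation}\label{e:error}
\phi=O(t^{8/5})\ \text{ near }S_{\rm orb},\qquad\phi=O(t^\lambda)\ \text{ near }S_{\rm con}.
\end{equation}
From now on we use the metric of $\Phi_t$.

Let $\rho>0$ be a function on $M$ that equals $r$ near $S_{\rm con}$, is comparable to $\max\{t,|y|\}$ on and near each $N_p$, and is comparable to $1$ elsewhere. For a fixed small $\epsilon_0$, the balls $B_z=B(z,\epsilon_0\rho(z))$ and their doubles have uniformly bounded geometry after rescaling by $\rho(z)^{-1}$. Define
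$$w_\nu=\begin{cases}(r/t)^\nu&\text{on the regions }\{r\leq t\}\text{ near }S_{\rm con},\\(t/\rho)^4&\text{elsewhere},\end{cases}$$
and
$$\|\eta\|_\nu=t^{-4}\|\eta\|_{L^2(M)}+\sup_{z\in M}\,w_\nu(z)^{-1}\|\eta\|_{C^{1,\alpha}_{\rm sc}(B_z)}.$$
Here $C^{1,\alpha}_{\rm sc}$ is the H\"older norm in which each derivative is weighted by $\rho(z)$. Let $\mathcal B_\nu$ be the Banach space of $G$-invariant $4$-forms for which $\|\cdot\|_\nu$ is finite.

Fix $\delta$ so small that Lemma \ref{l:lincone} applies at every point of $S_{\rm con}$. Then $w_\delta\leq c$ and $w_\delta^2\leq cw_{2\delta}$. On the annuli near $S_{\rm orb}$ we have $w_{2\delta}\sim t^{4/5}$, and the volume is comparable to $t^{32/5}$. On those near $S_{\rm con}$ we have $w_{2\delta}\sim1$, and the volume is comparable to $t^8$. So \eqref{e:error} gives
\begin{equation}\label{e:phi}
\|\phi\|_{2\delta}\leq ct^\epsilon,\qquad\epsilon=\min\{4/5,\lambda\}.
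\end{equation}

\subsection{Solving the equation}

\begin{prop}\label{p:inverse}
There is a linear map $\mathcal P:\mathcal B_{2\delta}\to\mathcal B_\delta$, bounded uniformly in $t$, such that $\mathcal P\psi$ is a section of $\Lambda_{\rm tan}$ and $d\mathcal P\psi=d\psi$. Moreover, $\mathcal P\psi$ is the sum of an ASD form and a smooth closed form, and is itself ASD on the regions $\{r\leq\frac32t\}$.
\end{prop}

\begin{proof}
Let $\mathcal E\subset L^2(M)$ be the closure of the space of differentials of compactly supported $3$-forms. Let $\psi_1$ be the orthogonal projection of $\psi$ onto $*\mathcal E$. Then $\psi-\psi_1$ is weakly closed because it is orthogonal to $*\mathcal E$. Also $*\psi_1$ is weakly closed because it lies in $\mathcal E$. Hence
$$\eta_0=\psi_1-*\psi_1$$
is $G$-invariant and ASD, with $d\eta_0=d\psi$ and $\|\eta_0\|_{L^2}\leq2\|\psi\|_{L^2}$. If $z$ lies outside the regions $\{r<t\}$, then \eqref{e:schauder} after rescaling gives
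\begin{equation}\label{e:outer}
\|\eta_0\|_{C^{1,\alpha}_{\rm sc}(B_z)}\leq c\big(\|\psi\|_{C^{1,\alpha}_{\rm sc}(2B_z)}+\rho(z)^{-4}\|\eta_0\|_{L^2}\big)\leq cw_\delta(z)\|\psi\|_{2\delta}.
\end{equation}

On $\{r<3t\}$ the structure $\Phi_t$ is exactly conical. Rescale this region by $t^{-1}$. This preserves the pointwise norms of the rescaled forms and multiplies their $L^2$ norms by $t^{-4}$. So Lemma \ref{l:lincone} applies with $A\leq c\|\psi\|_{2\delta}$. It gives a vector field $V_x$ near each $x\in S_{\rm con}$. We apply it at one point of each $G$-orbit and transport the result by $G$.

Let $\zeta$ be a radial cut-off function at scale $t$ that equals $1$ for $r\leq\frac32t$ and $0$ for $r\geq2t$. Define
$$\mathcal P\psi=\eta_0-\sum_{x\in S_{\rm con}}\L_{\zeta V_x}\Phi_{C_x}.$$
Each correction term is a smooth closed section of $\Lambda_{\rm tan}$, and is ASD where $\zeta=1$. Its $L^2$ norm is at most $ct^4\|\psi\|_{2\delta}$, because $\L_{V_x}\Phi_{C_x}$ involves only rates greater than $-4$. Its scaled $C^{1,\alpha}$ norm on $\{r\geq t/2\}$ is at most $c\|\psi\|_{2\delta}$. The weighted H\"older bound for $\mathcal P\psi$ therefore follows from Lemma \ref{l:lincone} on $\{r\leq t\}$ and from \eqref{e:outer} elsewhere.
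\end{proof}

\begin{proof}[Proof of Theorem \ref{t:glue}]
In each fiber, the $\Spin(7)$-structures near $\Phi_t$ form a graph over $\Lambda_{\rm tan}$. They are the forms
$$\Phi_t+\eta+F(\eta),\qquad\eta\in\Lambda_{\rm tan}\text{ small},\quad F(\eta)\in\Lambda_{27},$$
where $F$ is a fixed smooth $\Spin(7)$-equivariant map with $F(0)=0$ and $DF(0)=0$. Since $w_\delta\leq c$ and $w_\delta^2\leq cw_{2\delta}$, small sections satisfy
$$\|F(\eta)-F(\eta')\|_{2\delta}\leq c(\|\eta\|_\delta+\|\eta'\|_\delta)\|\eta-\eta'\|_\delta.$$
For the $L^2$ part of the norm, estimate one factor in $L^\infty$ and the other in $L^2$.

By \eqref{e:phi} and Proposition \ref{p:inverse}, for small $t$ the map
$$\eta\mapsto\mathcal P(\phi-F(\eta))$$
is a contraction on a ball of radius $ct^\epsilon$ in the space of sections of $\Lambda_{\rm tan}$ in $\mathcal B_\delta$. Let $\eta$ be its fixed point and put $\Phi^t=\Phi_t+\eta+F(\eta)$. Then
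$$d\Phi^t=d(\Phi_t+\phi)=d\tilde\Phi_t=0.$$

Up to a smooth closed term, $\eta$ is ASD, and $d\eta+dF(\eta)=d\phi$. Since $\eta$ is uniformly small, this is a small perturbation of an overdetermined elliptic system. Schauder estimates show inductively that $\eta$ is smooth. On $\{r\leq\frac32t\}$ the form $\eta$ is ASD, $\phi=0$, and the structure $\Phi_t$ is conical. The same estimates on scaled balls give $|\nabla^j\eta|=O(r^{\delta-j})$ for all $j$, with constants depending on $t$. This is \eqref{e:conical}. Finally, on a compact subset of $M_0$ we have $\Phi_t=\Phi$ for small $t$, and $\eta=O(t^{4+\epsilon})$ in $C^{1,\alpha}$.
\end{proof}

\section{Holonomy}\label{s:holonomy}

Let $(X,\sigma,G)$ be admissible. Section \ref{s:quotient} shows that $X/\sigma$ satisfies (A) and (B). Section \ref{s:proof} completes the proof of Theorem \ref{t:main}, and Section \ref{s:example} proves Corollary \ref{c:main}.

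\subsection{The conifold $X/\sigma$}\label{s:quotient}

By \cite{EGZ}, the class $2\pi c_1(L)$ contains a unique K\"ahler current $\omega$ with bounded local potentials that is smooth and Ricci-flat on $X^{reg}$. Uniqueness implies that $\omega$ is $G$-invariant and that $\sigma^*\omega=-\omega$. Scale the holomorphic volume form $\Omega$ so that $(\omega,\Omega)$ is an $\SU(4)$-structure, and choose its phase so that $\sigma^*\Omega=\bar\Omega$. Then $\Phi=\frac12\omega^2+\Re\Omega$ is invariant under $G$ and $\sigma$. It descends to $M_0=X^{reg}/\sigma$.

\begin{thm}[Hein-Sun, Zhang]\label{t:HSZ}
Suppose that the germ $(X,x)$ is biholomorphic to the germ at the vertex of a Calabi-Yau cone $(C,\omega_C)$ with smooth link. Then there is a biholomorphism $P$ from the second germ to the first such that $|\nabla^j(P^*\omega-\omega_C)|=O(r^{\lambda-j})$ for some $\lambda>0$ and all $j\geq0$.
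\end{thm}

This is \cite[Theorem 1.4]{HS} when $X$ is smoothable and the cones are strongly regular. Our $X$ is not smoothable, because $\Z_4$-points are rigid. We use the version without these assumptions, which is \cite[Theorem 1.4]{Zh} and the discussion following it; see also \cite[Proposition 5.14]{LM}.

\begin{lem}\label{l:node}
The image in $X/\sigma$ of each node $x$ satisfies {\rm(B)}, with cone $Q$.
\end{lem}

\begin{proof}
The involution does not fix $x$. Since $|G|$ is odd, no element of $G$ maps $x$ to $\sigma x$. So we may work on $X$ with the group $G_x$.

Embed $(X,x)$ equivariantly into its Zariski tangent space. Averaging gives a defining function that transforms by a character of $G_x$. The equivariant Morse lemma applies to such a function, since the vector field in Moser's proof can be averaged. It gives a biholomorphism $P_0:(\bar Q,0)\to(X,x)$ in which $G_x$ acts linearly.

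Let $P$ be as in Theorem \ref{t:HSZ}, and let $\mathsf A$ be the linear part of the automorphism $P_0^{-1}P$ of $(\bar Q,0)$. Then $\mathsf A$ preserves $Q$, and $(P_0\mathsf A)^{-1}P$ has the form $z+O(|z|^2)$. On the annulus of radius $r$ rescaled to unit size, this map is $O(r^{4/3})$-close to the identity in every $C^j$ norm. Hence $P_0\mathsf A$ also satisfies the estimate of Theorem \ref{t:HSZ}, with $\lambda$ replaced by $\min\{\lambda,4/3\}$. In this chart $G_x$ still acts linearly.

In the same chart, $\Omega$ is a holomorphic function times the volume form of the cone. This function is $c+O(r^{4/3})$, and comparison of volume forms gives $|c|=1$. We absorb $c$ into the volume form of the cone. Then \eqref{e:conical} holds. Comparing leading terms shows that $G_x$ preserves the K\"ahler form and the holomorphic volume form of $Q$. By Definition \ref{d:adm}(3) and Proposition \ref{p:quadric}, $Q$ is $G_x$-rigid.
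\end{proof}

The construction in the next proof is Joyce's \cite{J99}. We recall it in order to check equivariance.

\begin{lem}\label{l:orb}
The image in $X/\sigma$ of each $\Z_4$-point $p$ satisfies {\rm(A)}.
\end{lem}

\begin{proof}
By Theorem \ref{t:HSZ}, the lift of $\omega$ to the local uniformizing chart is H\"older continuous and positive at the origin. Its bounded potential is therefore $C^{2,\alpha'}$ for some $\alpha'>0$. The Monge-Amp\`ere equation and Schauder theory show that it is smooth.

Let $I_1$ be the complex structure on the tangent space $\R^8$ at the origin. It generates the orbifold group. A lift of $\sigma$ acts as an antilinear isometry $I_2$, with $I_2^2\in\langle I_1\rangle$. Since $I_2^2$ commutes with $I_2$, it equals $\pm1$. Since $p$ is an isolated fixed point, $I_2^2=-1$. With $I_3=I_1I_2$ we obtain a flat hyperk\"ahler structure, whose K\"ahler forms we call $\omega_1,\omega_2,\omega_3$. The orbifold group of $X/\sigma$ is the quaternion group $\Gamma_p=\langle I_1,I_2\rangle$.

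The condition $\sigma^*\Omega=\bar\Omega$ forces $\Omega=\pm\frac12(\omega_2+i\omega_3)^2$ at the origin. Replacing $I_2$ by $I_3$ if necessary, we may assume that the sign is $+$. Then
$$\Phi_0=\tfrac12(\omega_1^2+\omega_2^2-\omega_3^2)=\tfrac12\omega_2^2+\Re\Omega_2,\qquad\Omega_2=-\tfrac12(\omega_3+i\omega_1)^2 .$$
So $\Phi_0$ also comes from the $\SU(4)$-structure $(\omega_2,\Omega_2)$, whose complex structure is $I_2$.

The crepant resolution of $(\R^8,I_2)/\langle I_2\rangle$ is the total space $K_{\P^3}$. It carries Calabi's Ricci-flat metric $\omega'=\omega_2+dd^cv$, where $v=O(|y|^{-6})$ is radial \cite{Cal}. Outside the zero section,
$$\tfrac12\omega'^2+\Re\Omega_2=\Phi_0+d\beta_p,\qquad\beta_p=d^cv\wedge(\omega_2+\tfrac12dd^cv)=O(|y|^{-7}).$$
Any linear isometry that preserves $\Phi_0$ and commutes or anticommutes with $I_2$ lifts to $K_{\P^3}$ and preserves these forms. In particular $I_1$ lifts to an involution. It acts freely, because a quaternionic structure has no fixed point on $\P^3$. Put $N_p=N=K_{\P^3}/I_1$.

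An element of $G_p$ lifts to a linear isometry that preserves $\Phi_0$, commutes with $I_1$, and normalizes $\Gamma_p$. It conjugates $I_2$ to $\pm I_2$ or $\pm I_3$. The second case would exchange $\omega_2^2$ and $\omega_3^2$, which would change $\Phi_0$. So $G_p$ acts on $N_p$. We transport $N_p$ by $G$ to the other points of the orbit.
\end{proof}

\subsection{Proof of Theorem \ref{t:main}}\label{s:proof}

By Lemmas \ref{l:node} and \ref{l:orb}, Theorem \ref{t:glue} applies. It gives conifold structures $\Phi^t$ on $M$ with the required singularities.

We first show that $M$ is simply connected, as in \cite{J99}. Both $\pi_1(M_0)$ and $\pi_1(N)$ are $\Z_2$. The group $\Gamma_p=\pi_1(S^7/\Gamma_p)$ maps onto the first with kernel $\langle I_1\rangle$, and onto the second with kernel $\langle I_2\rangle$. By van Kampen's theorem, gluing in one copy of $N$ kills both groups. The remaining copies add nothing, because $\Gamma_p\to\pi_1(N)$ is onto.

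So the holonomy group of $\Phi^t$ is a connected subgroup of $\Spin(7)$. Suppose that it is a proper subgroup for a sequence $t\to0$. If it acts reducibly, there is a nonzero parallel trace-free symmetric endomorphism of $TM$. If it acts irreducibly, it is $\SU(4)$ or ${\rm Sp}(2)$ by Berger's classification, and there is a parallel complex structure. In either case we have a parallel trace-free endomorphism, which we normalize to have length $1$.

Since $\Phi^t\to\Phi$ in $C^1_{loc}(M_0)$, a subsequence converges to a parallel trace-free endomorphism of $TM_0$ of length $1$. Lift it to a $\sigma$-invariant endomorphism $\mathsf T$ on $X^{reg}$. The function $\langle\mathsf T,J\rangle$ is constant and changes sign under $\sigma$, so it vanishes. Now rescale at a node and pass to a subsequential limit. We obtain a parallel endomorphism of $TQ$ of length $1$ that is orthogonal to ${\rm Id}$ and $J$. This is impossible, because $Q$ has holonomy $\SU(4)$. Hence the holonomy group is $\Spin(7)$ for all small $t$.\qed

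\subsection{An example}\label{s:example}

On $\P(1,1,1,1,4,4)$, with coordinates $z_0,\ldots,z_5$, define
\begin{align*}
\sigma(z)&=(\bar z_1,-\bar z_0,\bar z_3,-\bar z_2,\bar z_5,\bar z_4),\\
\tau(z)&=(\varepsilon z_0,\varepsilon^{-1}z_1,\varepsilon^5z_2,\varepsilon^{-5}z_3,\varepsilon^3z_4,\varepsilon^{-3}z_5),\qquad\varepsilon=e^{2\pi i/9}.
\end{align*}
The involution $\sigma$ is the one used in \cite{J99}. It commutes with $\tau$. Let $\mathcal W$ be the space of $\tau$-invariant polynomials of weighted degree $12$. The map $f\mapsto\overline{f\circ\sigma}$ is an antilinear involution of $\mathcal W$, so its fixed points are Zariski dense. Let $f$ be a generic fixed point and put $X=\{f=0\}$.

\begin{prop}\label{p:example}
The triple $(X,\sigma,\langle\tau\rangle)$ is admissible, and $X$ has exactly two nodes.
\end{prop}

\begin{proof}
\emph{Singularities.} The space $\mathcal W$ contains
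$$z_4^3,\quad z_5^3,\quad z_0^6z_1^6,\quad z_2^6z_3^6,\quad z_0^6z_2^6,\quad z_1^6z_3^6,\quad z_0^{10}z_3^2,\quad z_1^{10}z_2^2 .$$
So its base locus in $\C^6$ lies in the union of the first four coordinate axes. By Bertini's theorem, $\{f=0\}\subset\C^6$ is smooth away from these axes. Let $x_0,\ldots,x_3$ be the corresponding points of the weighted projective space. Since $z_2^{11}z_1$ and $z_3^{11}z_0$ lie in $\mathcal W$, the points $x_2$ and $x_3$ are not singular points of $X$.

At $x_0$, the monomials
$$z_0^{12},\quad z_0^{11}z_1,\quad z_0^{11}z_2,\quad z_0^{11}z_3,\quad z_0^8z_4,\quad z_0^8z_5$$
have $\tau$-weights $3,1,7,6,2,5$ modulo $9$. None of them lies in $\mathcal W$, so $X$ is singular at $x_0$. On the other hand, $\mathcal W$ contains
$$z_0^7z_1z_4+z_0^7z_2z_5+z_0^{10}z_3^2 .$$
So the Hessian of a generic $f$ at $x_0$ is nondegenerate. Thus $x_0$ is a node, and so is $x_1=\sigma x_0$.

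The ambient space is singular only along the line $z_0=\cdots=z_3=0$. On this line $f=az_4^3+\bar az_5^3$ with $a\neq0$. This has three simple zeros. At each of them $z_0,\ldots,z_3$ are uniformizing coordinates for $X$, so they are $\Z_4$-points.\medskip

\emph{The involution.} A fixed point of $\sigma$ off this line would give a fixed point of a quaternionic structure on $\P^3$, and there are none. On the line, the fixed points are those with $|z_4|=|z_5|$. So the fixed points of $\sigma$ on $X$ are exactly the three $\Z_4$-points.\medskip

\emph{The symmetry.} The degree $12$ is the sum of the weights, so $K_X$ is trivialized by the Poincar\'e residue. This form is $\tau$-invariant because $f$ is invariant and $\det\tau=1$. The first Chern class of $L=\O(4)$ is preserved by $\tau$ and reversed by $\sigma$. The map $\tau$ fixes $x_0$ and $x_1$. It multiplies their local defining functions $f/z_0^{12}$ and $f/z_1^{12}$ by $\varepsilon^{-12}$ and $\varepsilon^{12}$. These are nontrivial cube roots of unity, so Definition \ref{d:adm}(3) holds.\medskip

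\emph{The fundamental group.} Let $X'$ be a nearby hypersurface of degree $12$ whose affine cone has an isolated singularity. The link of this cone is a simply connected $9$-manifold \cite[Theorem 5.2]{Mil}. Removing the three circles over the $\Z_4$-points and dividing by the free circle action gives $X'^{\,reg}$, which is therefore simply connected. Now $X'^{\,reg}$ is obtained from $X^{reg}$ by replacing punctured neighborhoods of the two nodes by disc bundles in $T^*S^4$. These pieces and their boundaries are simply connected. So $X^{reg}$ is simply connected by van Kampen's theorem.
\end{proof}

The two nodes are exchanged by $\sigma$. Theorem \ref{t:main} and Proposition \ref{p:example} therefore prove Corollary \ref{c:main}.

\section{Discussion}\label{s:discussion}

The group $G$ serves only to exclude the smoothing of the nodes. We expect that it can be dropped when the nodes of $X$ can be smoothed independently, by adjusting the complex structure of $X$ to cancel the obstruction. We have not proved this. Theorem \ref{t:cone} applies to other Calabi-Yau cones once (a) and (b) are known. Condition (a) is algebraic. We do not know an algebraic criterion for (b).

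Theorem \ref{t:glue} does not use that the cones are K\"ahler. It would apply to a rigid cone of holonomy $\Spin(7)$, but we have no compact conifold with such a cone to start from. Whether one exists remains open, as does the existence of compact $G_2$ conifolds with a non-flat cone.

A closer target is the problem of \cite{Chen}, namely compact holonomy $G_2$ spaces with nodes along circles. There the obstructions are sections of finite-dimensional bundles over the circles. A finite symmetry fixing the circles pointwise could act on the fibers without invariants, as $\Z_9$ does here. Carrying this out would require an equivariant twisted connected sum and an analogue of Lemma \ref{l:lincone} along an edge.

\end{document}
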